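\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hf}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\p}{\partial}
\newcommand{\on}{\operatorname}

\title[Lagrangian Haefliger knots]
{Lagrangian Haefliger knots in a \\ symplectic Calabi--Yau six-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed simply connected symplectic six-manifold with $c_1 = 0$ in which every Haefliger knot $S^3 \subset B^6$ is smoothly isotopic to a Lagrangian sphere. In particular it contains infinitely many Lagrangian spheres which are topologically isotopic but pairwise smoothly inequivalent. It also contains infinitely many which are homotopic but pairwise topologically inequivalent.
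\end{abstract}

\maketitle

\small
\tableofcontents
\normalsize

\setcounter{section}{-1}

\section{Introduction} \label{s:0}

\subsection{Statements of main results} \label{s:0.1}

Let $X$ be a symplectic manifold of dimension $2m$. A smoothly embedded sphere $S^m \subset X$ is a \emph{local knot} if it lies in the interior of a smoothly embedded ball $B^{2m} \subset X$. No condition is imposed on the symplectic form of the ball. We ask which local knots are isotopic to Lagrangian spheres.

Non-trivial examples can exist in one dimension only. For $m \ge 4$ every smooth $S^m \subset B^{2m}$ is unknotted \cite{H1}. For $m = 2$ a Lagrangian sphere has self-intersection $-2$, so it is never local. For $m = 3$ every knot is trivial in the PL and topological categories by a theorem of Zeeman \cite{Ze}, while Haefliger \cite{H2, H3} proved that the smooth knots $S^3 \subset S^6$ form an infinite cyclic group. We write $\Hf \in \Z$ for the corresponding invariant.

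Muller \cite{Mu} found a Lagrangian sphere for an exotic symplectic form on $\R^6$, and Smith and Thomas \cite{ST} asked whether ``contractible'' Lagrangian spheres of this kind occur in closed six-manifolds. Corti and Smith \cite{CS} studied a null-homologous Lagrangian sphere in a projective threefold which is not a vanishing cycle. To our knowledge, no non-trivial Haefliger knot was known to be Lagrangian in a closed symplectic manifold, and no two Lagrangian $3$-spheres in such a manifold were known to be topologically but not smoothly isotopic. We show that a single manifold accommodates all the knots.

\begin{theorem}[= Proposition~\ref{p:X} and Theorem~\ref{t:local}] \label{t:0.1}
There is a closed simply connected symplectic six-manifold $(X, \omega)$, with $c_1(X) = 0$ and $H^2(X, \Z) = \Z[\omega]$, which contains oriented Lagrangian spheres $L_n$, $n \in \Z$, such that $L_n$ is a local knot with $\Hf(L_n) = n$. Consequently:
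\begin{enumerate}
\item[(1)] Every local knot in $X$ is smoothly isotopic to a Lagrangian sphere.
\item[(2)] Any two of the $L_n$ are related by a topological ambient isotopy.
\item[(3)] If $|n| \ne |n'|$, no diffeomorphism of $X$ maps $L_n$ to $L_{n'}$.
\end{enumerate}
\end{theorem}

Knotting of a coarser kind takes place in the same manifold.

\begin{theorem}[= Theorem~\ref{t:top}] \label{t:0.2}
$X$ contains infinitely many mutually homotopic Lagrangian spheres, no two of which are related by a homeomorphism of $X$.
\end{theorem}

The proofs have three steps.

First, the knot type of a null-homologous sphere $L$ is read off from the manifold $Y$ obtained by surgery on it, which is the smooth model of a conifold transition. The relation $[L] = 0$ produces a new class $T \in H^2(Y)$ \cite{Cl, STY}, and $H_2(Y) \cong H_2(X \setminus L)$ records how surfaces link with $L$; see Lee--Lin--Wang \cite[Theorem~1.14 and \S 5.2]{LLW}. If the cubic form of $Y$ has no mixed terms in $T$ and $[\omega]$, then Wall's classification \cite{Wa} splits $Y$ as a connected sum, and this confines $L$ to a ball (cf.~Proposition~\ref{p:local}). The Haefliger invariant is then $(4T^3 - p_1 \cdot T)/24$.

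Second, $X$ is the symplectic sum \cite{Go} of two blow-ups of $\PP^3$ along a K3 surface $D$, on the pattern of a Tyurin degeneration \cite{Ty}. The centers of the blow-ups are symplectic surfaces in $D$ which are holomorphic for different complex structures, and between two blow-ups the symplectic class of $D$ travels a long way. The construction is encoded by a polygon in the K3 lattice (cf.~Proposition~\ref{p:polygon}). Paths of symplectic forms were turned into circle actions in \cite{FGM}, and the freedom offered by the K3 lattice was used for this purpose by Kotschick \cite{Ko} and Tolman \cite{To}.

Third, a Lagrangian $2$-sphere in $D$ on which the normal bundle of $D$ has degree one lifts to a Lagrangian $3$-sphere in $X$, by the Lagrangian circle bundle construction (cf.~\cite{Bi}). We use $2$-spheres in classes $\alpha + n\delta$ with $\delta^2 = 0$. The polygon is chosen so that the mixed terms of the cubic form vanish for every $n$, while $p_1 \cdot T$ moves in steps of $24$. This is the content of \eqref{e:key}.

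\subsection{Motivation and further questions}

The Lagrangian knot problem asks to what extent the Lagrangian condition restricts the isotopy class of an embedding \cite{EP2}. In simple ambient manifolds it does so severely. Lagrangian planes in the standard $\R^4$ which are flat at infinity are trivial \cite{EP}, Lagrangian spheres in $S^2 \times S^2$ are unknotted \cite{Hi}, and there are smooth unknottedness theorems for monotone Lagrangians in $\R^{2m}$, $m \ge 4$ \cite{DE}. In the other direction, Vidussi \cite{Vi} found smoothly knotted Lagrangian tori in four-manifolds. The knotted spheres of Seidel \cite{Se} are smoothly isotopic to one another, and the recent high dimensional counterexample to the nearby Lagrangian conjecture \cite{OA} concerns Hamiltonian isotopy.

Theorem~\ref{t:0.1} shows that compactness, simple connectivity, integrality of $[\omega]$ and $c_1 = 0$ together impose no restriction on the Haefliger invariant. The ball containing $L_n$ is not a Darboux ball, so the theorem says nothing about knots in the standard $\R^6$ or $T^*S^3$. Nor do we claim that $X$ is K\"ahler. It would be interesting to know whether a non-trivial Haefliger knot can be Lagrangian for a K\"ahler form on a compact threefold.

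\section{Knot invariants from surgery} \label{s:1}

This section is purely topological. We recall the theorems of Wall and Haefliger, and deduce a numerical criterion for a $3$-sphere to be a local knot.

\begin{convention}
Manifolds are smooth and oriented. Homology and cohomology have integer coefficients unless stated otherwise. A submanifold is identified with its Poincar\'e dual, and a class of top degree with its integral.
\end{convention}

\subsection{Preliminaries on six-manifolds and Haefliger knots}

By a \emph{Wall manifold} we mean a closed simply connected spin six-manifold with torsion-free homology. By duality it is enough that $H_2$ be torsion-free.

\begin{theorem}[{Wall \cite[Theorem~5]{Wa}}] \label{t:wall}
Wall manifolds are classified up to orientation-preserving diffeomorphism by $b_3$, the group $H^2$, the symmetric trilinear cup product form on $H^2$, and the linear form $p_1$ on $H^2$. Such data are realized if and only if $b_3$ is even and $4x^3 \equiv p_1 \cdot x \pmod{24}$ for all $x \in H^2$.
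\end{theorem}

Let $L$ be a framed $3$-sphere in a six-manifold $X$. Surgery on $L$ gives
$$
Y = \big(X \setminus (S^3 \times \on{int} B^3)\big) \cup (B^4 \times S^2), \qquad C := \{0\} \times S^2,
$$
so that $Y \setminus C \cong X \setminus L$. We orient $C$ as a meridian having linking number $1$ with $L$. If $X = S^6$, then $H^2(Y)$ is generated by the class $T$ with $T \cdot C = 1$.

\begin{theorem}[{Haefliger \cite{H2, H3}, Wall \cite[\S 4]{Wa}}] \label{t:haefliger}
For $L \subset S^6$ the number
\begin{equation} \label{e:H}
\Hf(L) = \tfrac{1}{24}\,(4T^3 - p_1(Y) \cdot T)
\end{equation}
does not depend on the framing. It defines a bijection from the set of smooth isotopy classes of oriented knots $S^3 \subset S^6$ to $\Z$.
\end{theorem}

The overall sign of $\Hf$ is a matter of convention. By \eqref{e:seifert} below, \eqref{e:H} is equivalent to Takase's formula $\Hf = (\xi^2 - \sigma(V))/8$ in terms of a Seifert manifold \cite{Ta}.

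\subsection{The cubic form after surgery}

For the rest of this section, $X$ is a Wall manifold with
\begin{equation} \label{e:hyp}
H^2(X) = \Z\,\omega, \qquad \omega^3 > 1.
\end{equation}
Let $L \subset X$ be a $3$-sphere which bounds a compact $4$-dimensional submanifold $V \subset X$. Let $\xi \in H^2(V)$ be the Euler class of the normal bundle of $V$, let $\omega_V := \omega|_V$, and let $\sigma(V)$ be the signature. Since $\p V = S^3$, we have $H^2(V) \cong H^2(V, \p V)$, so products of classes in $H^2(V)$ are integers.

We frame $L$ by its normal direction in $V$ together with a trivialization of the normal $2$-plane bundle of $V$ along $L$. Then $V$ is capped off in $Y$ by a disc $B^4 \times \{{\rm pt}\}$. Let $T \in H^2(Y)$ be the class of the resulting closed submanifold $\hat V$.

\begin{lemma} \label{l:surgery}
$Y$ is a Wall manifold with $b_3(Y) = b_3(X)$ and $H^2(Y) = \Z\omega \oplus \Z T$, where $\omega \cdot C = 0$ and $T \cdot C = 1$. The numbers $\omega^3$ and $p_1 \cdot \omega$ are the same on $Y$ as on $X$, and
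\begin{equation} \label{e:seifert}
T\omega^2 = \omega_V^2, \quad T^2\omega = \xi\, \omega_V, \quad T^3 = \xi^2, \quad p_1 \cdot T = \xi^2 + 3\sigma(V).
\end{equation}
\end{lemma}

\begin{proof}
In the exact sequence
$$
H_3(X) \to H_3(X, X \setminus L) \cong \Z \to H_2(X \setminus L) \to H_2(X) \to 0
$$
the first map is intersection with $[L] = 0$. Hence $H_2(X \setminus L) \cong \Z^2$, and the meridian generates the kernel of the map to $H_2(X)$. The complement $X \setminus L$ is simply connected and spin. Adding the codimension four submanifold $C$ changes neither $\pi_1$ nor $H_2$. So $Y$ is a Wall manifold with the stated $H^2$, and $\chi(Y) = \chi(X) + 2$ gives $b_3(Y) = b_3(X)$.

The class $\omega$ has a representative supported away from $L$, so $\omega^3$ and $p_1 \cdot \omega$ are unchanged. Finally \eqref{e:seifert} follows by restriction to $\hat V$, using $T|_{\hat V} = \xi$, $p_1(Y)|_{\hat V} = p_1(\hat V) + \xi^2$ and the signature theorem.
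\end{proof}

\begin{lemma} \label{l:Q}
The rational number
\begin{equation} \label{e:Q}
Q(L) := T^2\omega - (T\omega^2)^2/\omega^3
\end{equation}
depends only on the homeomorphism type of the pair $(X, L)$.
\end{lemma}

\begin{proof}
We have $H^2_c(X \setminus L) = H^2(X, L) \cong H^2(X)$. Thus every triple product containing $\omega$ can be computed on $X \setminus L$. The class $T \in H^2(X \setminus L)$ takes the value $\pm 1$ on a generator of $\ker(H_2(X \setminus L) \to H_2(X))$. This determines it up to $T \mapsto \pm T + k\omega$, which leaves \eqref{e:Q} unchanged. A homeomorphism reversing the sign of $\omega$ also reverses the orientation, and the two changes of sign cancel.
\end{proof}

\subsection{A criterion for local knots}

\begin{proposition} \label{p:local}
\begin{itemize}
\item[(i)] If $L \subset X$ is a local knot, then $\Hf(L)$ does not depend on the ball containing $L$, and $|\Hf(L)|$ depends only on the diffeomorphism type of the unoriented pair $(X, L)$.
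\item[(ii)] Suppose that $L = \p V$ with $\omega_V^2 = \xi\,\omega_V = 0$ and $\xi^2 = -1$. Then $L$ is a local knot, and $\Hf(L) = -(1 + \sigma(V))/8$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Surgery on a local knot, with any framing, gives $X \# N$, where $N$ results from the same surgery in $S^6$. The generator $T$ of $H^2(N)$ is the only class on $X \# N$ with $T \cdot C = 1$ and $T\omega^2 = 0$. Hence \eqref{e:H} can be evaluated without reference to the ball. A change of orientations affects at most its sign.

(ii) By Lemma~\ref{l:surgery}, the cubic form of $Y$ is
\begin{equation} \label{e:diag}
(a\omega + tT)^3 = \omega^3 a^3 - t^3.
\end{equation}
By Theorem~\ref{t:wall} there is a Wall manifold $N$ with $b_3(N) = 0$ and $H^2(N) = \Z T_N$, such that $T_N^3 = -1$ and $p_1 \cdot T_N = p_1 \cdot T$. The same theorem gives an orientation-preserving diffeomorphism $f: Y \to X \# N$. The Hessian of \eqref{e:diag} vanishes exactly on the lines spanned by $\omega$ and $T$, and these lines cannot be interchanged because $\omega^3 > 1$. Hence $f^*\omega = \omega$, and $f_*[C]$ generates $H_2(N)$.

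Homotopic embeddings of $S^2$ in a six-manifold are isotopic, so we may assume that $f(C)$ lies in the summand $N$. Since $\pi_2({\rm SO}(4)) = 0$, the result of surgery on a $2$-sphere, together with its belt sphere $S^3$, is independent of the framing. Surgery on $C$ returns $(X, L)$. Surgery on $f(C)$ gives $(X \# \Sigma, L')$, where $L' \subset \Sigma$ and $\Sigma$ is obtained from $N$ by killing $H_2(N)$. The manifold $\Sigma$ is a homotopy $6$-sphere, hence diffeomorphic to $S^6$. Therefore $L$ lies in a ball.

The class $T$ of Lemma~\ref{l:surgery} satisfies $T \cdot C = 1$ and $T\omega^2 = 0$, so it is the class used in (i). By \eqref{e:H} and \eqref{e:seifert}, $24\,\Hf(L) = -4 - (-1 + 3\sigma(V))$.
\end{proof}

\section{K3 surfaces and polygons of symplectic classes} \label{s:2}

In \S\ref{s:2.1} we collect consequences of the Torelli theorem for symplectic forms on a K3 surface. In \S\ref{s:2.2} they are used to attach a symplectic blow-up of $\PP^3$ to a polygonal path in the K3 lattice.

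\subsection{Standard symplectic forms} \label{s:2.1}

Let $\Lambda = U^{3} \oplus E_8(-1)^{2}$ be the K3 lattice, of signature $(3, 19)$. A \emph{root} is a vector $\beta \in \Lambda$ with $\beta^2 = -2$. We fix one of the two continuous choices of orientation of the positive $3$-planes in $\Lambda_\R$.

\begin{definition}
Let $D$ be a smooth K3 surface with a marking $H^2(D) \cong \Lambda$. A symplectic form $\eta$ on $D$ is \emph{standard} if it is K\"ahler for some complex structure, with holomorphic $2$-form $\Omega$, such that $([\eta], [\on{Re}\Omega], [\on{Im}\Omega])$ is positively oriented.
\end{definition}

Let $\K$ be the set of pairs $(\kappa, \Pi)$ with the following properties: $\kappa \in \Lambda_\R$ has $\kappa^2 > 0$, $\Pi \subset \kappa^\perp$ is a positive $2$-plane, and no root is orthogonal to both $\kappa$ and $\Pi$. We orient $\Pi$ so that $\R\kappa \oplus \Pi$ is positively oriented. By the Torelli theorem and the surjectivity of the period map, $\K$ is a component of the moduli space of marked K3 surfaces with a K\"ahler class, and it carries a smooth universal family \cite[VIII.12--14]{BHPV}. Here $\kappa$ is the K\"ahler class and $\Pi$ is spanned by $[\on{Re}\Omega]$ and $[\on{Im}\Omega]$.

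The Ricci-flat K\"ahler form $\eta_\kappa$ varies smoothly in this family. By hyperk\"ahler rotation, \emph{every non-zero real linear combination of $\eta_\kappa$, $\on{Re}\Omega$ and $\on{Im}\Omega$ is standard}.

The next lemma is well known (cf.~\cite{AV}).

\begin{lemma} \label{l:standard}
\begin{itemize}
\item[(i)] Standard forms in the same class are related by a diffeomorphism preserving the markings.
\item[(ii)] A closed form sufficiently $C^\infty$-close to a standard form is standard.
\item[(iii)] Let $\eta$ be standard. Any smooth path in $\{v \in \Lambda_\R \mid v^2 > 0\}$ starting at $[\eta]$ is the path of classes of a smooth path of standard forms starting at $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $\K \to \{v^2 > 0\}$, $(\kappa, \Pi) \mapsto \kappa$, is a submersion. Each fiber is the complement of a locally finite union of complex hypersurfaces in a connected complex manifold, so it is non-empty and connected.

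Cohomologous K\"ahler forms on one complex surface are isotopic by Moser's theorem. Applying Moser's theorem again along a path in a fiber gives (i). A local section of the submersion gives standard forms $\eta_v$, depending smoothly on the class $v$ near $[\eta]$, and by (i) we may assume $\eta_{[\eta]} = \eta$. If $\eta'$ is closed and close to $\eta$, the segment from $\eta'$ to $\eta_{[\eta']}$ consists of cohomologous symplectic forms. This gives (ii). For (iii), pull the submersion back to the parameter interval. A surjective submersion onto an interval with connected fibers has a smooth section through any given point. Trivialize the universal family along such a section and use (i).
\end{proof}

\begin{lemma} \label{l:surfaces}
Let $\eta$ be a standard form with class $v \in \Lambda$.
\begin{itemize}
\item[(i)] Every $c \in \Lambda$ with $c^2 > 0$ and $c \cdot v > 0$ is represented by a connected embedded symplectic surface.
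\item[(ii)] Every root $\beta$ with $\beta \cdot v = 0$ is represented by an embedded Lagrangian sphere.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:standard} (i), it suffices in each case to find the surface for one standard form of class $v$.

(i) Write $v = \lambda c + u$ with $\lambda > 0$ and $u \in c^\perp$. The space $c^\perp$ has signature $(2, 19)$. For a positive $2$-plane $\Pi \subset c^\perp$, let $u_-$ be the component of $u$ orthogonal to $\Pi$, and put $\kappa = \lambda c + u_-$. The open set of planes $\Pi$ for which $\kappa^2 > 0$ is non-empty. Indeed, if $u^2 > 0$ take $\Pi \ni u$, and if $u^2 < 0$ or $u = 0$ take $\Pi \perp u$. If $u$ is a non-zero isotropic vector, then $u_-^2$ can be made arbitrarily small, since ${\rm O}(c^\perp)$ contains elements rescaling $u$.

Choose $\Pi$ very general in this open set, so that $\Lambda \cap \Pi^\perp = \Lambda \cap \Q c$. Then $(\kappa, \Pi) \in \K$. The corresponding K3 surface has Picard rank one, and $c$ is ample because $\kappa \cdot c > 0$. In Picard rank one an ample linear system has no base points \cite{SD}, so $c$ is the class of a smooth connected curve. Since $v - \kappa \in \Pi$, there is $z \in \mathbb{C}$ such that the standard form $\eta_\kappa + \on{Re}(z\Omega)$ has class $v$. It agrees with $\eta_\kappa$ on the curve.

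(ii) Choose a very general positive vector $u \in \{v, \beta\}^\perp$, and let $\Pi$ be spanned by $v$ and $u$. Then $\Lambda \cap \Pi^\perp = \Z\beta$. Choose $\kappa \in \Pi^\perp$ with $\kappa^2 > 0$ and $\kappa \cdot \beta \ne 0$. On the K3 surface given by $(\kappa, \Pi)$, one of $\pm\beta$ is effective by Riemann--Roch. As the Picard group is $\Z\beta$, it is the class of a smooth rational curve. This curve is Lagrangian for the standard form $\on{Re}(z\Omega)$ of class $v$.
\end{proof}

\subsection{Two operations on anticanonical pairs} \label{s:2.2}

A \emph{pair} $(M, D)$ will mean a closed symplectic six-manifold $(M, \omega)$ with a marked symplectic K3 surface $D \subset M$, such that $\omega|_D$ is standard and $c_1(M) = [D]$. Its \emph{normal class} is $e = [D]|_D \in \Lambda$.

Let $\pi: P \to D$ be the normal circle bundle, and let $\theta$ be a connection form, normalized so that $d\theta$ is the pullback of a form representing $e$. By the symplectic neighborhood theorem, a neighborhood of $D$ is the symplectic cut \cite{Le} at $\tau = 0$ of
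\begin{equation} \label{e:collar}
\big(P \times (-\epsilon, 0],\ \pi^*(\omega|_D) + d(\tau\theta)\big),
\end{equation}
where $\tau$ is the coordinate on the interval.

\begin{lemma}[Inflation] \label{l:inflate}
Let $(M, D)$ be a pair, let $v = [\omega|_D]$, and suppose that $(v + \tau e)^2 > 0$ for $0 \le \tau \le t$. Then $M$ has a symplectic form of class $[\omega] + t[D]$ for which $(M, D)$ is again a pair.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:standard} (iii) there are standard forms $\eta_\tau$ of class $v + \tau e$ with $\eta_0 = \omega|_D$. Choose connection forms $\theta_\tau$, smooth in $\tau$, with $d\theta_\tau = \pi^*(\p_\tau \eta_\tau)$. The form
$$
\pi^*\eta_\tau + d\tau \wedge \theta_\tau
$$
on $P \times [0, t]$ is closed and non-degenerate. It has the same restriction to $P \times \{0\}$ as \eqref{e:collar}, so the two collars glue symplectically. Undo the cut at $\tau = 0$, attach the new collar, and cut at $\tau = t$.

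The result is identified with $M$ by a diffeomorphism which is the identity on $D$ and outside a neighborhood of $D$. The area of a normal disc has grown by $t$, which gives the class. Cutting at intermediate levels gives a deformation to $\omega$, so $c_1$ is unchanged.
\end{proof}

\begin{lemma}[Blow-up, cf.~\cite{Mc}] \label{l:blowup}
Let $(M, D)$ be a pair, and let $Z \subset D$ be a connected symplectic surface of class $c$. Let $\phi: \tilde M \to M$ be the blow-up along $Z$, with exceptional divisor $E$, and let $\tilde D \cong D$ be the proper transform. For small $\epsilon > 0$ there is a symplectic form of class $\phi^*[\omega] + \epsilon[\tilde D]$ for which $(\tilde M, \tilde D)$ is a pair. We have $E|_{\tilde D} = c$, and the normal class of $\tilde D$ is $e - c$.
\end{lemma}

\begin{proof}
Identify a neighborhood of $Z$ with a neighborhood of the zero section in the sum of symplectic normal bundles $N_{Z/D} \oplus N_{D/M}|_Z$, so that $D$ corresponds to the first summand. Give $Z$ a complex structure and make both summands holomorphic line bundles. The resulting complex structure is tamed by $\omega$ near $Z$. Extend it to a tame almost complex structure $J$ on $M$, and blow up holomorphically.

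Let $\gamma$ be a closed form representing $-E$ which is positive on the fibers of $E \to Z$. The form $\phi^*\omega$ is non-negative on complex tangent lines, and vanishes only on those tangent to these fibers. By compactness $\frac12\phi^*\omega + \epsilon\gamma$ is taming for small $\epsilon$. If $\rho$ is a closed form representing $[D]$, then $\frac12\omega + \epsilon\rho$ tames $J$ for small $\epsilon$. Hence
$$
\phi^*\omega + \epsilon(\phi^*\rho + \gamma)
$$
is symplectic. It has the required class since $[\tilde D] = \phi^*[D] - E$, and this is also $c_1(\tilde M)$. Its restriction to $\tilde D$ is standard by Lemma~\ref{l:standard} (ii). The divisors $E$ and $\tilde D$ meet transversally along $Z$, which gives the last assertion.
\end{proof}

For $a \in H^2(M)$, the usual blow-up formulas in complex dimension three read
\begin{equation} \label{e:blowup}
(\phi^*a + xE)^3 = a^3 + x^2\ell, \qquad p_1(\tilde M) \cdot (\phi^*a + xE) = p_1(M) \cdot a + \ell,
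\end{equation}
where
\begin{equation} \label{e:ell}
\ell := -3\,(a|_D \cdot c) - \nu x, \qquad \nu := \deg N_{Z/M} = c^2 + e \cdot c.
\end{equation}
Indeed, $\phi^*a \cdot E^2 = -a \cdot Z$ and $E^3 = -\nu$. The ruled surface $E$ has signature zero, so $p_1 \cdot E = E^3$. Under the blow-up $c_1^2 \cdot a$ decreases by $a \cdot Z$ and $c_2 \cdot a$ increases by $a \cdot Z$, and $p_1 = c_1^2 - 2c_2$.

\begin{proposition} \label{p:polygon}
Let $v_0, v_1, \ldots, v_{r+1} \in \Lambda$ with $v_0 = 0$ and $v_1 = 4H$, where $H^2 = 4$. Put
$$
c_j := 2v_j - v_{j-1} - v_{j+1}.
$$
Suppose that for $1 \le j \le r$ we have $c_j^2 > 0$ and $c_j \cdot v_j > 0$, and that every point of the segment $[v_j, v_{j+1}]$ has positive square. Then there is a pair $(M, D)$ with the following properties.
\begin{itemize}
\item[(i)] $M$ is obtained from $\PP^3$ by blowing up successively connected surfaces of classes $c_1, \ldots, c_r$ in the proper transforms of a quartic, and $D$ is the last proper transform.
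\item[(ii)] $H^2(M)$ is freely generated by the pullbacks $h, E_1, \ldots, E_r$ of the hyperplane class and the exceptional divisors, with $h|_D = H$ and $E_j|_D = c_j$.
\item[(iii)] The symplectic class is $4(r+1)h - \sum_j (r + 1 - j)E_j$. It restricts to $v_{r+1}$ on $D$, and the normal class is $v_{r+1} - v_r$.
\end{itemize}
\end{proposition}

\begin{proof}
Vectors of square $4$ in $\Lambda$ are primitive and form one orbit of ${\rm O}(\Lambda)$. The stabilizer of $H$ contains an element reversing the orientation of positive $3$-planes, namely $-1$ on a summand $U \subset H^\perp$. So a smooth quartic has a marking for which the Fubini--Study form of class $4h$ restricts to a standard form of class $v_1$. This is the case $r = 0$.

Suppose that we have a pair with restricted class $v_j$ and normal class $v_j - v_{j-1}$. Lemma~\ref{l:surfaces} (i) provides a surface of class $c_j$. Blow it up by Lemma~\ref{l:blowup}. The normal class becomes $v_j - v_{j-1} - c_j = v_{j+1} - v_j$, and the restricted class becomes $v_j + \epsilon(v_{j+1} - v_j)$. Now apply Lemma~\ref{l:inflate} with $t = 1 - \epsilon$. The two steps together add $4h - E_1 - \cdots - E_j$ to the symplectic class, and the claim follows by induction.
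\end{proof}

\section{The manifold $X$} \label{s:3}

We now specify a closed polygon in $\Lambda$. Its two halves give two pairs, whose symplectic sum is $X$.

\subsection{A closed polygon}

Let $\Lambda_0$ be the even lattice with basis $H, p, q, \alpha$ and Gram matrix
\begin{equation} \label{e:gram}
\begin{pmatrix}
4 & 1 & 2 & -1 \\
1 & 6 & 7 & -3 \\
2 & 7 & 6 & -3 \\
-1 & -3 & -3 & -2
\end{pmatrix}.
\end{equation}
The leading principal minors are $4, 23, -54, 184$, so the signature is $(2, 2)$. By Nikulin \cite[Theorem~1.12.4]{Ni}, an even lattice of signature $(t_+, t_-)$ embeds primitively in an indefinite even unimodular lattice of signature $(l_+, l_-)$ whenever $t_\pm \le l_\pm$ and $2(t_+ + t_-) \le l_+ + l_-$. We fix a primitive embedding $\Lambda_0 \subset U^2 \oplus E_8(-1)^2$.

Let $\delta, \delta'$ be a basis of the remaining summand $U$ of $\Lambda$, with $\delta^2 = \delta'^2 = 0$ and $\delta \cdot \delta' = 1$. Put
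$$
H' := \delta' + 2\delta, \qquad g := 4H - p.
$$
Then $H'^2 = 4$ and
\begin{equation} \label{e:g}
g \cdot H = 15, \quad g \cdot p = -2, \quad g \cdot q = 1, \quad g \cdot \alpha = -1, \quad g^2 = 62.
\end{equation}

Set $v_0 = v_8 = 0$ and define $v_1, \ldots, v_7$ by the following table. The other columns follow from \eqref{e:gram} and \eqref{e:g}.
$$
\begin{array}{c|l|r|r|l|r|r}
j & v_j & v_j^2 & v_j \cdot v_{j+1} & c_j & c_j^2 & c_j \cdot v_j \\ \hline
1 & 4H & 64 & 120 & 2p + \delta & 24 & 8 \\
2 & 2g - \delta & 248 & 372 & -p & 6 & 4 \\
3 & 3g - 2\delta & 558 & 741 & q & 6 & 3 \\
4 & 4g - q - 3\delta & 990 & 1238 & \alpha - q & 10 & 1 \\
5 & 5g - q - \alpha - 4\delta & 1548 & 1858 & 0 & 0 & 0 \\
6 & 6g - q - 2\alpha - 5\delta & 2230 & -20 & 2v_6 - v_5 - v_7 & 3148 & 2622 \\
7 & 4H' & 64 & 0 & 2v_7 - v_6 & 2566 & 148
\end{array}
$$
All points of $[v_j, v_{j+1}]$ have positive square for $1 \le j \le 6$. For $j \le 5$ this is because $v_j \cdot v_{j+1} > 0$, and for $j = 6$ it is because $20^2 < 2230 \cdot 64$.

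Proposition~\ref{p:polygon} therefore applies to $v_0, v_1, \ldots, v_5$ and to $v_8, v_7, v_6, v_5$. Call the resulting pairs $(M_-, D)$ and $(M_+, D)$. Both symplectic forms restrict to standard forms of class $v_5$, and we identify the two copies of $D$ by Lemma~\ref{l:standard} (i). Let $\eta$ be the common form on $D$. Since $c_5 = 0$, the normal classes are $e$ and $-e$, where
\begin{equation} \label{e:e}
e := v_5 - v_4 = g - \alpha - \delta.
\end{equation}
We record that
\begin{equation} \label{e:alpha}
e \cdot \alpha = 1, \qquad v_5 \cdot \alpha = 0, \qquad e \cdot \delta = v_5 \cdot \delta = \alpha \cdot \delta = 0.
\end{equation}
The symplectic class of $M_-$ is
$$
w := 20h - 4E_1 - 3E_2 - 2E_3 - E_4.
$$

\subsection{The symplectic sum and its topology}

Let $X_\pm$ be the compact manifold with boundary $P$ obtained from $M_\pm$ by undoing the cut along $D$. The normal classes being opposite, the two collars \eqref{e:collar} fit together to $P \times (-\epsilon, \epsilon)$ with the form $\pi^*\eta + d(\tau\theta)$. This defines the symplectic sum \cite{Go}
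$$
(X, \omega) := X_- \cup_P X_+, \qquad \omega|_P = \pi^*\eta.
$$
From now on $\omega$ also denotes its cohomology class.

\begin{proposition} \label{p:X}
$X$ is a Wall manifold with $c_1(X) = 0$, $H^2(X) = \Z\omega$ and $\omega^3 > 1$.
\end{proposition}

\begin{proof}
By \eqref{e:alpha} the class $e$ is primitive. So $P$ is simply connected, with $H^2(P) = \Lambda/\Z e$. As $M_\pm$ is simply connected, van Kampen's theorem shows that $X_\pm$, and then $X$, are simply connected.

The Thom isomorphism and $H_1(D) = 0$ give $H^2(X_\pm) = H^2(M_\pm)/\Z[D]$ and an injection $H_2(X_\pm) \to H_2(M_\pm)$. In particular $H^3(X_\pm)$ is torsion-free. The Mayer--Vietoris sequence is
\begin{equation} \label{e:MV}
\begin{split}
0 \to H^2(X) &\to H^2(X_-) \oplus H^2(X_+) \to \Lambda/\Z e \\
&\to H^3(X) \to H^3(X_-) \oplus H^3(X_+).
\end{split}
\end{equation}

Let $\Lambda_\pm \subset \Lambda$ be the image of $H^2(M_\pm)$. From the table,
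$$
\Lambda_- = \Lambda_0 \oplus \Z\delta, \qquad \Lambda_+ \otimes \Q = \Q H' \oplus \Q v_5 \oplus \Q e, \qquad \Lambda_- + \Lambda_+ = \Lambda_0 \oplus U.
$$
These have ranks $5$, $3$ and $6$, and the last one is primitive in $\Lambda$. Hence the map to $\Lambda/\Z e$ in \eqref{e:MV} has torsion-free cokernel, so $H^3(X)$ and $H_2(X)$ are torsion-free. The source of this map has rank $4 + 2$ and its image has rank $5$, so $b_2(X) = 1$.

The class $c_1(X)$ restricts on $X_\pm$ to the image of $c_1(M_\pm) = [D]$, which is zero. By \eqref{e:MV} it vanishes, and $X$ is spin. The symplectic classes of $M_\pm$ are integral and agree on $D$, so $\omega$ is integral. Its restriction to $X_-$ is the image of $w - [D] = 16h - 3E_1 - 2E_2 - E_3$. Since $h, E_1, E_2, E_3$ form a basis of $H^2(X_-)$, the class $\omega$ is primitive. Finally, $\omega^3$ is the sum of the cubes of the symplectic classes of $M_-$ and $M_+$, which are positive integers.
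\end{proof}

\section{From roots to Lagrangian knots} \label{s:4}

In this section we prove Theorems~\ref{t:0.1} and \ref{t:0.2}. Certain classes on $M_-$ give Lagrangian spheres in $X$ together with Seifert manifolds, and the invariants of \S\ref{s:1} become intersection numbers on $M_-$.

\subsection{Lagrangian spheres and their Seifert manifolds}

\begin{proposition} \label{p:sphere}
Let $A \in H^2(M_-)$ and suppose that $\beta := A|_D$ satisfies
\begin{equation} \label{e:root}
\beta^2 = -2, \qquad e \cdot \beta = 1, \qquad v_5 \cdot \beta = 0.
\end{equation}
Then there is a Lagrangian sphere $L_A \subset X$ bounding a submanifold $V \subset X$ with
\begin{equation} \label{e:V}
\omega_V^2 = Aw^2, \quad \xi\,\omega_V = A^2w, \quad \xi^2 = A^3 - 4, \quad \sigma(V) = \tfrac13(p_1 \cdot A - A^3) - 1,
\end{equation}
where the right hand sides are computed on $M_-$.
\end{proposition}

\begin{proof}
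By Lemma~\ref{l:surfaces} (ii), $\beta$ is the class of a Lagrangian sphere $S \subset (D, \eta)$. Put $L_A := \pi^{-1}(S) \subset P$. It is Lagrangian because $\omega|_P = \pi^*\eta$. It is the circle bundle of a line bundle of degree one on $S^2$, hence a $3$-sphere.

Consider the complex line bundle on $M_-$ with first Chern class $A$. Its restriction to $D$ has a section vanishing transversally exactly on $S$. Pull this section back to a tubular neighborhood of $D$, and extend it to a section on $M_-$ transverse to zero. The zero set is a closed $4$-manifold $W$ of class $A$, which near $D$ is the union of the normal discs over $S$. Its normal Euler class is $A|_W$, so
$$
3\sigma(W) = p_1 \cdot A - A^3.
$$

Undoing the cut along $D$ turns $W$ into a submanifold $V \subset X_-$ with boundary $L_A$, diffeomorphic to the complement of an open tubular neighborhood of $S$ in $W$. The self-intersection of $S$ in $W$ is $e \cdot \beta = 1$. Thus the intersection form of $W$ is the orthogonal sum of that of $V$ and $\Z[S] \cong \langle 1 \rangle$. It follows that $\sigma(V) = \sigma(W) - 1$, and that for $a, a' \in H^2(M_-)$,
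$$
a|_V \cdot a'|_V = A\,a\,a' - (a \cdot S)(a' \cdot S).
$$
Now use $\omega_V = w|_V$ and $\xi = A|_V$, with $w \cdot S = 0$ and $A \cdot S = -2$.
\end{proof}

\subsection{Intersection numbers on $M_-$}

From \eqref{e:gram} we find
\begin{gather*}
(H \cdot c_1,\ H \cdot c_2,\ H \cdot c_3,\ H \cdot c_4) = (2, -1, 2, -3), \\
c_1 \cdot c_2 = -12, \qquad c_1 \cdot c_3 = 14, \qquad c_1 \cdot c_4 = -20, \\
c_2 \cdot c_3 = -7, \qquad c_2 \cdot c_4 = 10, \qquad c_3 \cdot c_4 = -9.
\end{gather*}
The normal degrees $\nu_j = c_j^2 + (v_j - v_{j-1}) \cdot c_j$ of the four centers are $32, 14, 7, 17$. Let $a = yh + \sum_j x_jE_j$. Applying \eqref{e:blowup} four times gives
\begin{equation} \label{e:cubic}
a^3 = y^3 + \sum\nolimits_{j=1}^4 x_j^2\,\ell_j, \qquad p_1 \cdot a = 4y + \sum\nolimits_{j=1}^4 \ell_j,
\end{equation}
where, by \eqref{e:ell},
\begin{align*}
\ell_1 &= -6y - 32x_1, \\
\ell_2 &= 3y + 36x_1 - 14x_2, \\
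\ell_3 &= -6y - 42x_1 + 21x_2 - 7x_3, \\
\ell_4 &= 9y + 60x_1 - 30x_2 + 27x_3 - 17x_4.
\end{align*}

\begin{lemma} \label{l:key}
For $n \in \Z$ let $A_n := nE_1 + 2nE_2 + E_3 + E_4$. Then $A_n|_D = \alpha + n\delta$ satisfies \eqref{e:root}, and for all $t$,
\begin{equation} \label{e:key}
(A_n + tw)^3 = 3 + 7739\,t^3, \qquad p_1 \cdot A_n = 3 - 24n.
\end{equation}
\end{lemma}

\begin{proof}
We have $c_1 + 2c_2 = \delta$ and $c_3 + c_4 = \alpha$, so the first claim follows from \eqref{e:alpha}. For $a = A_n + tw$ we have $y = 20t$ and
\begin{align*}
(x_1, x_2, x_3, x_4) &= (n - 4t,\ 2n - 3t,\ 1 - 2t,\ 1 - t), \\
(\ell_1, \ell_2, \ell_3, \ell_4) &= (8t - 32n,\ 8n - 42t,\ -7 - t,\ 10 - 7t).
\end{align*}
The four terms of the cubic in \eqref{e:cubic} are
\begin{align*}
x_1^2\ell_1 &= -32n^3 + 264n^2t - 576nt^2 + 128t^3, \\
x_2^2\ell_2 &= 32n^3 - 264n^2t + 576nt^2 - 378t^3, \\
x_3^2\ell_3 &= -7 + 27t - 24t^2 - 4t^3, \\
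x_4^2\ell_4 &= 10 - 27t + 24t^2 - 7t^3.
\end{align*}
Their sum is $3 - 261t^3$, and $y^3 = 8000t^3$. At $t = 0$ the sum of the $\ell_j$ is $3 - 24n$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{theorem} \label{t:local}
The Lagrangian sphere $L_n := L_{A_n}$ is a local knot with $\Hf(L_n) = n$. Statements (1)--(3) of Theorem~\ref{t:0.1} hold.
\end{theorem}

\begin{proof}
By \eqref{e:key} we have $A_n^3 = 3$ and $A_n^2w = A_nw^2 = 0$. So \eqref{e:V} gives
$$
\omega_V^2 = \xi\,\omega_V = 0, \qquad \xi^2 = -1, \qquad \sigma(V) = -8n - 1.
$$
By Proposition~\ref{p:X}, $X$ satisfies \eqref{e:hyp}. Proposition~\ref{p:local} (ii) shows that $L_n$ is local with $\Hf(L_n) = n$.

By the disc theorem, any two local knots can be moved into the same ball by smooth ambient isotopies. An isotopy of $3$-spheres in $S^6$ can be made to miss a point. Hence local knots with the same invariant are smoothly isotopic in $X$, by Theorem~\ref{t:haefliger}. This proves (1). By Zeeman's theorem \cite{Ze}, any two knots in the ball are related by a PL ambient isotopy fixing its boundary. This proves (2). Statement (3) follows from Proposition~\ref{p:local} (i).
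\end{proof}

\begin{theorem} \label{t:top}
Infinitely many of the Lagrangian spheres $L_A \subset X$ are mutually homotopic and have pairwise non-homeomorphic pairs $(X, L_A)$.
\end{theorem}

\begin{proof}
For $\beta \in \Lambda_0$ let $A(\beta) \in H^2(M_-)$ be the unique class restricting to $\beta$. This is the linear map
$$
H \mapsto h, \qquad p \mapsto -E_2, \qquad q \mapsto E_3, \qquad \alpha \mapsto E_3 + E_4 = A_0.
$$
Let $\Gamma \subset \Lambda_0 \otimes \mathbb{C}$ be the plane conic defined by \eqref{e:root}. It contains $\alpha$.

We first show that $\Gamma$ has infinitely many integral points. The components of $e$ and $v_5$ in $\Lambda_0$ are $g - \alpha$ and $5g - q - \alpha$. They span a lattice $\Lambda_1$ of determinant $62 \cdot 1548 - 310^2 = -124$. Its orthogonal complement $\Lambda_2 \subset \Lambda_0$ has rank two, and modulo squares its determinant is $-124 \cdot 184$, that is, $-2 \cdot 23 \cdot 31$. So $\Lambda_2$ is indefinite and does not represent zero. By Pell's equation it has a hyperbolic isometry, and some power of this extends to $\Lambda_0$ by the identity on $\Lambda_1$. Since $\alpha \notin \Lambda_1 \otimes \Q$, the projection of $\alpha$ to $\Lambda_2 \otimes \Q$ is non-zero, hence of non-zero square. Thus $\Gamma$ is irreducible, and the orbit of $\alpha$ is an infinite subset of $\Gamma \cap \Lambda_0$.

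By \eqref{e:seifert} and \eqref{e:V}, the invariant \eqref{e:Q} of $L_{A(\beta)}$ is the value at $\beta$ of the quadratic polynomial
$$
Q(\beta) = A(\beta)^2w - (A(\beta)w^2)^2/\omega^3.
$$
We claim that it is not constant on $\Gamma$. The vector $u = 17H + 77p - 90q + 11\alpha$ is orthogonal to $g$, $q$ and $\alpha$, so it is tangent to $\Gamma$ at $\alpha$. Polarizing \eqref{e:cubic} gives
$$
A_0\,w\,h = 1, \qquad A_0\,w\,E_2 = -4, \qquad A_0\,w\,E_3 = 0.
$$
Since also $A_0^2w = A_0w^2 = 0$, the derivative of $Q$ at $\alpha$ in the direction $u$ is
$$
2A_0\,w\,A(u) = 2(17 + 4 \cdot 77) \ne 0.
$$
Therefore $Q$ is finite-to-one on $\Gamma$, and takes infinitely many values on $\Gamma \cap \Lambda_0$. By Lemma~\ref{l:Q} we obtain infinitely many pairwise non-homeomorphic pairs $(X, L_A)$.

All the spheres $L_A$ are null-homologous. By Whitehead's exact sequence, the kernel of $\pi_3(X) \to H_3(X)$ is the cokernel of the evaluation $\omega^2: H_4(X) \to \Z$, which is finite. So infinitely many of these spheres lie in one homotopy class.
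\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} E.~Amerik and M.~Verbitsky, \emph{Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. \textbf{97} (2015), 44--50.

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem{Bi} P.~Biran, \emph{Lagrangian non-intersections}, Geom. Funct. Anal. \textbf{16} (2006), 279--326.

\bibitem{Cl} C.~H.~Clemens, \emph{Double solids}, Adv. Math. \textbf{47} (1983), 107--230.

\bibitem{CS} A.~Corti and I.~Smith, \emph{Conifold transitions and Mori theory}, Math. Res. Lett. \textbf{12} (2005), 767--778.

\bibitem{DE} G.~Dimitroglou Rizell and J.~D.~Evans, \emph{Unlinking and unknottedness of monotone Lagrangian submanifolds}, Geom. Topol. \textbf{18} (2014), 997--1034.

\bibitem{EP} Y.~Eliashberg and L.~Polterovich, \emph{Local Lagrangian $2$-knots are trivial}, Ann. of Math. \textbf{144} (1996), 61--76.

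\bibitem{EP2} Y.~Eliashberg and L.~Polterovich, \emph{The problem of Lagrangian knots in four-manifolds}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 313--327.

\bibitem{FGM} M.~Fern\'andez, A.~Gray and J.~W.~Morgan, \emph{Compact symplectic manifolds with free circle actions, and Massey products}, Michigan Math. J. \textbf{38} (1991), 271--283.

\bibitem{Go} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem{H1} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. \textbf{36} (1961), 47--82.

\bibitem{H2} A.~Haefliger, \emph{Knotted $(4k-1)$-spheres in $6k$-space}, Ann. of Math. \textbf{75} (1962), 452--466.

\bibitem{H3} A.~Haefliger, \emph{Differentiable embeddings of $S^n$ in $S^{n+q}$ for $q > 2$}, Ann. of Math. \textbf{83} (1966), 402--436.

\bibitem{Hi} R.~Hind, \emph{Lagrangian spheres in $S^2 \times S^2$}, Geom. Funct. Anal. \textbf{14} (2004), 303--318.

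\bibitem{Ko} D.~Kotschick, \emph{Free circle actions with contractible orbits on symplectic manifolds}, Math. Z. \textbf{252} (2006), 19--25.

\bibitem{LLW} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Towards $A + B$ theory in conifold transitions for Calabi--Yau threefolds}, J. Differential Geom. \textbf{110} (2018), 495--541.

\bibitem{Le} E.~Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem{Mc} D.~McDuff, \emph{Examples of simply-connected symplectic non-K\"ahlerian manifolds}, J. Differential Geom. \textbf{20} (1984), 267--277.

\bibitem{Mu} M.-P.~Muller, \emph{Une structure symplectique sur $\R^6$ avec une sph\`ere lagrangienne plong\'ee et un champ de Liouville complet}, Comment. Math. Helv. \textbf{65} (1990), 623--663.

\bibitem{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. \textbf{14} (1980), 103--167.

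\bibitem{OA} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem{Se} P.~Seidel, \emph{Lagrangian two-spheres can be symplectically knotted}, J. Differential Geom. \textbf{52} (1999), 145--171.

\bibitem{ST} I.~Smith and R.~P.~Thomas, \emph{Symplectic surgeries from singularities}, Turkish J. Math. \textbf{27} (2003), 231--250; arXiv:math/0212213.

\bibitem{STY} I.~Smith, R.~P.~Thomas and S.-T.~Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. \textbf{62} (2002), 209--242.

\bibitem{Ta} M.~Takase, \emph{A geometric formula for Haefliger knots}, Topology \textbf{43} (2004), 1425--1447.

\bibitem{To} S.~Tolman, \emph{Non-Hamiltonian actions with isolated fixed points}, Invent. Math. \textbf{210} (2017), 877--910.

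\bibitem{Ty} A.~N.~Tyurin, \emph{Fano versus Calabi--Yau}, in The Fano Conference, Univ. Torino, 2004, 701--734.

\bibitem{Vi} S.~Vidussi, \emph{Lagrangian surfaces in a fixed homology class: existence of knotted Lagrangian tori}, J. Differential Geom. \textbf{74} (2006), 507--522.

\bibitem{Wa} C.~T.~C.~Wall, \emph{Classification problems in differential topology. V. On certain $6$-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

\bibitem{Ze} E.~C.~Zeeman, \emph{Unknotting combinatorial balls}, Ann. of Math. \textbf{78} (1963), 501--526.

\end{thebibliography}

\end{document}
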